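\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{notations}{Notations and conventions}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\HT}{HT}
\newcommand{\bA}{\mathbb A}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bW}{\mathbb W}
\newcommand{\Ql}{\overline{\mathbb Q}_{\ell}}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sE}{\mathcal E}
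\newcommand{\sH}{\mathcal H}
\newcommand{\sS}{\mathcal S}
\newcommand{\sV}{\mathcal V}

\begin{document}

\title[Tate twists and regular motives]
{Tate twists of Galois representations arising from regular motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider motives over totally real fields with Hodge numbers at most one and
full symplectic or odd orthogonal monodromy, subject in the symplectic case to a
condition at one prime. We prove that, in the tensor category generated by their
Galois representations and those of CM motives, every effective object occurs
without Tate twist in the cohomology of smooth projective varieties. As a
consequence, the Hodge and Tate conjectures imply the general Hodge conjecture
for all products of varieties whose cohomology is made of such motives.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be an $\ell$-adic representation of the absolute Galois group of a number
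field $k$. Call $V$ \emph{effective} if all its Hodge--Tate weights are
nonnegative. Call it \emph{geometric} if each irreducible constituent of $V$ is a
subquotient of $H^{\star}(Y_{\bar k},\Ql)$ for some smooth projective $k$-scheme
$Y$. No Tate twist is allowed in this definition, so geometric representations
are effective.

Grothendieck's general Hodge conjecture \cite{Gro}, and its $\ell$-adic
counterpart, say that a piece $V$ of the cohomology of a variety is supported in
codimension $c$ as soon as $V(c)$ is effective. What they add to the usual Hodge
and Tate conjectures is the prediction that $V(c)$ is geometric. To verify it one
has to produce a new variety from a numerical condition on $V$.

For Hodge structures on abelian varieties the prediction was studied
systematically by Abdulali. He proved it for CM-type \cite{Ab05}, for many abelian
varieties with semisimple Hodge group \cite{Ab97,Ab02}, and for those of PEL-type
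whose simple factors are of type IV with signatures $(p,q)$ satisfying $|p-q|=1$
\cite{Ab12}. In the CM case the usual Hodge conjecture has recently been announced
\cite{OAI}, and the general one follows. These results cover all powers of a
variety. They depend on the fact that an effective polarizable Hodge structure of
weight one comes from an abelian variety, and there is no such existence theorem
in higher weight. Already for a Calabi--Yau threefold $X$ the twist
$(\bigwedge^2H^3(X))(1)$ is effective, and to realize it on a fourfold is the
cohomological side of a conjecture of Voisin \cite{Voi}.

Our purpose is to prove the $\ell$-adic prediction for \emph{all tensor
constructions} on a class of motives which have arbitrary rank and level, and which
in general do not come from abelian varieties. Let $M_1,\dots,M_r$ be motives with
rational coefficients over totally real fields, with Hodge numbers at most one.
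Suppose that each $M_i$ either has odd rank and full orthogonal monodromy, or has
full symplectic monodromy and a prime at which the local monodromy operator has an
odd number of Jordan blocks of some size. Then every effective Tate twist of every
subquotient of every tensor product of the $M_i$ and of CM motives is geometric.
This is contained in Theorem~\ref{main}. It follows that the Hodge and Tate
conjectures imply the general Hodge conjecture for the corresponding products of
varieties (Theorem~\ref{ghc}), for instance for all powers of a suitably generic
Calabi--Yau threefold with $h^{2,1}=1$ over a totally real field.
Theorem~\ref{main} is unconditional, but it is a statement about Galois
representations: we construct the varieties which the general Hodge conjecture
requires, and not the algebraic cycles.

A highest weight argument, taken from \cite{Ab12}, reduces the problem to exterior
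powers $\bigwedge^pM$. By Patrikis and Taylor \cite{PT}, $M$ is potentially
automorphic, so one looks for $\bigwedge^pM$ on a fibre variety over a unitary
Shimura variety. The usual fibre varieties give a twist of it which is far too
large, because of the gaps between the Hodge--Tate weights of $M$. We treat the
gaps in two different ways. Those lying between the $p$-th smallest and the $p$-th
largest weight are filled with Hecke characters, which enlarges the Shimura
variety. The others are carried by an abelian scheme of type IV, in general not of
PEL-type. The resulting cohomological degree is exactly the level of
$\bigwedge^pM$.

The device of adding a Hecke character and using endoscopy is due to Blasius and
Rogawski \cite{BR}; see also Shin \cite{Shin}. For $p=1$, that is, for $M$ itself,
nothing else is needed; our concern is with the higher exterior powers. The abelian
scheme combines Mumford's corestriction \cite{Mum} with twisting by Hodge
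structures of CM-type, as in van Geemen \cite{vG} and in \cite{Ab12}. We identify
Galois representations by means of the congruence relation, following an idea of
Nekov\'a\v r \cite{Nek}.

\begin{notations}
We fix a prime $\ell$ and an isomorphism $\Ql\cong\bC$. The absolute Galois group
of $k$ is $\Gamma_k$. Over a number field, Galois representations are continuous,
finite dimensional over $\Ql$, unramified almost everywhere, and de Rham above
$\ell$. For $\tau\colon k\to\Ql$, the multiset of Hodge--Tate weights is
$\HT_\tau(V)$; that of $\Ql(-1)$ is $\{1\}$. Frobenius elements are geometric. If
$F$ is a CM field, $F^+$ is its maximal totally real subfield.

Tensor products of geometric representations are geometric. If $k'/k$ is finite,
then $V$ is geometric if and only if $V|_{\Gamma_{k'}}$ is, because regarding a
$k'$-scheme as a $k$-scheme induces its cohomology. Effectivity is also unaffected.
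We therefore enlarge $k$ whenever convenient.
\end{notations}

\section{Monodromy groups and automorphic representations}
\label{groups}

For a semisimple representation $V$, let $G(V)$ be the identity component of the
Zariski closure of the image of $\Gamma_k$, and $G'(V)$ its derived group. For each
$\tau$, the Hodge--Tate decomposition defines a conjugacy class of cocharacters
$\mu_\tau$ of $G(V)$. The weights of $\mu_\tau$ on a representation of $G(V)$ are
its $\tau$-Hodge--Tate weights.

\begin{definition}
\label{admissible}
Let $F_0$ be a totally real or CM field. A representation $\rho$ of $\Gamma_{F_0}$
of dimension $n\geq2$ is \emph{admissible} if
\begin{itemize}
\item[(a)] it belongs to a weakly compatible system which is pure, regular, totally
odd and polarized, in the sense of \cite{BLGGT,PT};
\item[(b)] the set $\HT_\tau(\rho)=\{h_1<\dots<h_n\}$ does not depend on $\tau$;
\item[(c)] $G'(\rho)$ is $SL_n$, or $Sp_n$, or $SO_n$ with $n$ odd, or $G_2$ with
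$n=7$, in its standard representation;
\item[(d)] either $n$ is odd, or $F_0$ is totally real and has a finite place
$v\nmid\ell$ at which, for some $s$, the monodromy operator of $\rho$ has an odd
number of Jordan blocks of size $s$.
\end{itemize}
\end{definition}

If $w$ is the weight of $\rho$, then $h_i+h_{n+1-i}=w$ by \cite[Lemma~1.2]{PT}.
We put
\[
b_i=\tfrac w2-h_i,\qquad\text{so that}\qquad b_1>\dots>b_n,\quad b_{n+1-i}=-b_i.
\]

\begin{remark}
\label{motives}
Let $X$ be smooth and projective over a totally real field, and let
$M\subset H^w(X)$ be the image of an algebraic projector with rational
coefficients. If the Hodge numbers of $M$ are at most one, then its semisimplified
$\ell$-adic realization satisfies (a) and (b). For $M=H^w(X)$ see the proof of
\cite[Corollary~2.3]{PT}. In general compatibility follows from \cite{KM}, and the
polarization of $H^w(X)$ defined by an ample class restricts to a perfect
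$(-1)^w$-symmetric pairing $M\otimes M\to\bQ_\ell(-w)$. Condition (d) holds
whenever the monodromy operator at some place has rank one or rank $n-1$. For
example, the motives of even rank $n$ in the Dwork family \cite{HSBT} are admissible
at all parameters in $\bQ\smallsetminus\bZ[1/\ell(n+1)]$ outside a thin set.
\end{remark}

Let $F$ be an imaginary CM field. An automorphic representation of $GL_n(\bA_F)$
has \emph{exponents} $a_1,\dots,a_n\in\frac12\bZ$ at $\tau\colon F\to\bC$ if its
Langlands parameter there is $z\mapsto\bigoplus_i(z/\bar z)^{a_i}$.

\begin{proposition}
\label{automorphy}
Let $\rho$ be admissible of weight $w$. There exist an imaginary CM field
$F\supset F_0$ with $F^+\neq\bQ$, a finite place $v$ of $F^+$ inert in $F$, and a
conjugate self-dual cuspidal representation $\pi$ of $GL_n(\bA_F)$, such that
\begin{enumerate}
\item $\pi$ has exponents $b_1,\dots,b_n$ at every $\tau$;
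\item for a finite order twist $\rho'$ of $\rho|_{\Gamma_F}$ and almost all primes
$\mathfrak q$, the Frobenius eigenvalues of $\rho'$ are $(N\mathfrak q)^{w/2}$ times
the Satake parameters of $\pi_{\mathfrak q}$;
\item the monodromy operator of the parameter of $\pi_v$ has an odd number of Jordan
blocks of some size.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Theorems~A and~2.1]{PT}, a system as in (a) becomes a sum of systems
attached to regular algebraic polarizable cuspidal representations over a finite CM
extension $F'$ of $F_0$, which can be taken totally real if $F_0$ is. By (c), $\rho$
is irreducible on every open subgroup. Hence there is only one summand, and it stays
cuspidal under successive quadratic base changes \cite{AC}.

Adjoin a real quadratic irrationality to $F'$. If the result is imaginary, call it
$F$; in this case $n$ is odd. Otherwise call it $F^+$, and let $F$ be a totally
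imaginary quadratic extension of it. When $n$ is even, choose this extension to be
inert at a place $v$ above the place in (d). When $n$ is odd, let $v$ be any inert
place.

The unitary normalization of the cuspidal representation over $F$ satisfies (1). It
is conjugate self-dual up to a finite order character coming from $F^+$, whose sign
is the same at all real places, and a finite order twist removes this character
(cf.\ \cite[Lemma~4.1.4]{CHT}). This gives $\pi$. Statement (3) is automatic for odd
$n$. For even $n$ it follows from local-global compatibility, including the
monodromy operator \cite{Car}.
\end{proof}

We next recall the multiplicity formula for unitary groups. Let
$\Pi=\Pi_1\boxplus\dots\boxplus\Pi_t$ be a representation of $GL_N(\bA_F)$, where
the $\Pi_j$ are distinct, cuspidal, and conjugate self-dual of sign $(-1)^{N-1}$.
Let $\sS$ be the $\mathbb F_2$-vector space with basis the $\Pi_j$. For a place $u$
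of $F^+$ not split in $F$, let $\sS_u$ be the $\mathbb F_2$-vector space whose basis
is the set of irreducible constituents of the parameter of $\Pi_u$ which are
conjugate self-dual of sign $(-1)^{N-1}$. For split $u$ put $\sS_u=0$. The
localization map $\sS\to\sS_u$ sends $\Pi_j$ to the sum of these constituents, each
taken with its multiplicity in $\Pi_{j,u}$.

Fix a Whittaker datum for the quasi-split group. The characters $\eta_u$ of $\sS_u$
then correspond bijectively to the pairs $(V_u,\sigma_u)$, where $V_u$ is a
hermitian space of rank $N$ and $\sigma_u$ belongs to the $L$-packet of $\Pi_u$ on
$U(V_u)$. The value of $\eta_u$ on the image of $\sum_j\Pi_j$ is the Hasse invariant
of $V_u$ relative to the quasi-split space.

\begin{theorem}[Mok \cite{Mok}; Kaletha, M\'{\i}nguez, Shin and White \cite{KMSW}]
\label{multiplicity}
Suppose that $\eta_u=1$ for almost all $u$, and that $\prod_u\eta_u$ is trivial on
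$\sS$. Then the $V_u$ are the localizations of a hermitian space $V$ over $F$, and
$\bigotimes_u\sigma_u$ occurs in the discrete spectrum of $U(V)$.
\end{theorem}

\begin{proof}[Reference to proof]
The first assertion is the Hasse principle. For the second in this form see
\cite[\S2.3]{CZ}. The results which were assumed in \cite{Mok} are supplied by
\cite{AGIKMS,HD}.
\end{proof}

\section{Dominating Representations}

We begin with the Galois analogue of the main theorem of \cite{Ab05}.

\begin{lemma}
\label{characters}
An effective character is geometric.
\end{lemma}

\begin{proof}
A de Rham character $\chi$ comes from an algebraic Hecke character. After enlarging
$k$, its weight at $\tau$ is therefore $f(\tau|_E)$, where $E\subset k$ is a Galois
imaginary CM field and $f(s)+f(\bar s)$ is a constant $w$. As $f\geq0$, it is the
sum of the characteristic functions of $w$ CM-types of $E$. Each of these is the
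weight function of a character in $H^1$ of an abelian variety with complex
multiplication by $E$. The quotient of $\chi$ by the product of these characters has
all weights zero, so it has finite order.
\end{proof}

\begin{definition}
A representation $U$ is \emph{sharp} if it is geometric and $\min\HT_\tau(U)=0$ for
every $\tau$.
\end{definition}

Let $\rho$ be admissible, and enlarge the base field so that its image lies in
$G(\rho)$. For each group in Definition~\ref{admissible}(c), the weights of the
standard representation form a chain $e_1>\dots>e_n$ in the dominance order, and the
longest element of the Weyl group reverses this chain. For $1\leq p\leq n/2$ let
\[
U_p(\rho)\subset\Bigl(\bigwedge\nolimits^p\rho\Bigr)(h_1+\dots+h_p)
\]
be the twist of the constituent with highest weight $e_1+\dots+e_p$. That
constituent has lowest weight $e_{n+1-p}+\dots+e_n$. Taking $\mu_\tau$ dominant, we
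find that for every $\tau$
\begin{equation}
\label{range}
\min\HT_\tau(U_p(\rho))=0,\qquad\max\HT_\tau(U_p(\rho))=w_p:=2(b_1+\dots+b_p).
\end{equation}
Moreover $U_p(\rho)$ is pure of weight $w_p$.

\begin{proposition}
\label{reduction}
Let $\rho_1,\dots,\rho_r$ be admissible, and suppose that all the $U_p(\rho_i)$ are
geometric. Then every effective subquotient of a tensor product of characters and of
copies of the $\rho_i$ and their duals is geometric.
\end{proposition}

\begin{proof}
By \eqref{range}, $U_p(\rho_i)$ is sharp. So is $U_p(\rho_i)^\vee(-w_p)$, by
Poincar\'e duality and the hard Lefschetz theorem. For each group in
Definition~\ref{admissible}(c), the highest weights of these representations
generate the monoid of dominant weights of $G'(\rho_i)$.

Let $G$ be the group attached to the direct sum of the $\rho_i$, the cyclotomic
character, and the characters in question. We may assume that the Galois image lies
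in $G$ and that the given subquotient $U$ is irreducible. Write the simply connected
cover of the derived group $G'$ as a product of almost simple groups $H_j$, and let
$(\lambda_j)_j$ be the highest weight of $U$. Each $\rho_i$ is nontrivial on exactly
one $H_j$, which maps onto $G'(\rho_i)$ by an isogeny; we then say that $i$ belongs
to $j$.

Each $G'(\rho_i)$ is simply connected or adjoint. If it is simply connected for some
$i$ belonging to $j$, then $\lambda_j$ is a dominant weight of that group. If not,
the center of $H_j$ acts trivially on all the $\rho_i$, hence on $U$, and
$\lambda_j$ is a dominant weight of $G'(\rho_i)$ for any $i$ belonging to $j$. Thus,
on $G'$, the highest weight of $U$ is a sum of highest weights of sharp irreducible
representations $T_1,\dots,T_m$ of $G$.

Let $U_0\subset T_1\otimes\dots\otimes T_m$ be generated by the product of the
highest weight vectors. It is geometric. Its lowest weight is the sum of the lowest
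weights of the factors, so it is sharp. Since $U$ and $U_0$ are isomorphic
irreducible representations of $G'$, we have $U\cong U_0\otimes\chi$ for a character
$\chi$ of $G$. The weight of $\chi$ at $\tau$ is $\min\HT_\tau(U)\geq0$. By
Lemma~\ref{characters}, $\chi$ is geometric, and therefore so is $U$.
\end{proof}

The next lemma will be used to recognize $U_p(\rho)$ in cohomology.

\begin{lemma}
\label{recognition}
Let $R$ and $H$ be representations of $\Gamma_k$. Assume that, at almost all primes
of degree one, every Frobenius eigenvalue on $H$ is a Frobenius eigenvalue on $R$.
Assume also that, for some $\tau$, the largest element $t$ of $\HT_\tau(R)$ has
multiplicity one and lies in $\HT_\tau(H)$. Then, after a finite extension of $k$
and of $\tau$, the irreducible constituent of $R$ having $t$ as a $\tau$-weight is a
constituent of $H$.
\end{lemma}

\begin{proof}
We may take $R$ and $H$ semisimple. Let $P_g$ be the characteristic polynomial of
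$g$ on $R$. By the Chebotarev density theorem $P_g(g)^{\dim H}$ vanishes on $H$ for
all $g\in\Gamma_k$, hence for all $g\in G=G(R\oplus H)$. Enlarge $k$ so that the
Galois image lies in $G$. Choose a maximal torus $T$, and a Borel subgroup containing
it, for which $\mu_\tau$ is a dominant cocharacter. If $x$ is a weight of $T$ on $H$,
then $\prod_y(x-y)$ vanishes on $T$, where $y$ runs over the weights of $R$. As $T$
is irreducible, $x$ is a weight of $R$.

Let $R_0$ and $H_0$ be irreducible constituents of $R$ and $H$ having $t$ as a
$\tau$-weight. Their highest weights are weights of $R$ on which $\mu_\tau$ is at
least $t$. There is only one such weight, so $R_0\cong H_0$.
\end{proof}

\section{Abelian Schemes of Type IV}
\label{typeIV}

Let $F$ be an imaginary CM field, $d=[F^+:\bQ]$, $\Phi$ a CM-type of $F$, and
$\tau_0\in\Phi$. For an abelian scheme $\sA\to S$ we write $\sH(\sA)$ for the local
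system formed by the first cohomology groups of the fibres. If $F$ acts on $\sA$ up
to isogeny, then $\sH(\sA)\otimes\Ql$ is the sum of eigenspaces $\sV_\tau$. Put
\[
\sE=\bigotimes_{\tau\in\Phi}\End(\sV_\tau).
\]
Clearly $\sE(-d)$ occurs in the relative cohomology of a power of $\sA$. When only
one place is indefinite, a single twist is enough, provided that we change the
abelian scheme.

\begin{theorem}
\label{kuga}
Let $S$ be smooth and projective over a number field $k\subset\bC$, and let
$\sA\to S$ be an abelian scheme with an action of $F$ up to isogeny. Suppose that,
over $\bC$, both Hodge types $(1,0)$ and $(0,1)$ occur in $\sV_{\tau_0}$, and only
one of them occurs in $\sV_\tau$ for every other $\tau\in\Phi$. Then
$H^i(S_{\bar k},\sE^{\otimes a})(-a)$ is geometric for all $i$, $a\geq0$.
\end{theorem}

\begin{proof}
We may assume $S$ geometrically connected. Let $L\subset\bC$ be the Galois closure
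of $F$. On $S_{\bC}$ form the tensor product over $L$
\[
\bW=\bigotimes_{\tau\in\Phi}\bigl(\sH(\sA)\otimes_{F,\tau}L\bigr).
\]
As a rational variation of Hodge structure, it is a direct summand of
$\sH(\sA)^{\otimes d}\otimes_{\bQ}L$. So it is polarizable of weight $d$ and has a
lattice. For $s\in\Gal(L/\bQ)$ the $s$-eigenspace of $\bW_{\bC}$ is
$\bigotimes_{\tau\in\Phi}\sV_{s\tau}$. Since $s\Phi$ is a CM-type, it contains
exactly one of $\tau_0$ and $\bar\tau_0$. The eigenspace therefore has exactly two
Hodge types, of the form
\[
(m_s+1,\ d-1-m_s)\qquad\text{and}\qquad(m_s,\ d-m_s),
\]
and complex conjugation gives $m_s+m_{\bar s}=d-1$.

Let $C$ be the Hodge structure on $L$ whose $s$-eigenline has type
$(m_s,m_{\bar s})$. It is polarizable because $L$ is a CM field. Then
$\Hom_L(C,\bW)$ is a polarizable variation of type $\{(1,0),(0,1)\}$ with a lattice.
Hence it equals $\sH(\sB)$ for a polarized abelian scheme $\sB\to S_{\bC}$
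\cite[4.4.3]{De71}. As $C$ has rank one over $L$,
\[
\End_L(\bW)=\End_L(\sH(\sB)).
\]
This variation is thus a direct summand both of
$\End(\sH(\sA)^{\otimes d}\otimes L)$ and of
$\End(\sH(\sB))\cong\sH(\sB)^{\otimes2}(1)$. After extension of scalars it contains
$\sE$ as the eigenspace for $s=1$.

Choose a finitely generated extension $K\subset\bC$ of $k$ over which $\sB$ and its
polarization are defined and $S$ has a point $x$. The common summand gives morphisms
in both directions between the two variations above. At $x$ they are Hodge classes
on abelian varieties, so by Deligne \cite[2.9, 2.11]{De82} they are fixed by
$\Gamma_K$ after a finite extension of $K$. They are also fixed by the geometric
fundamental group, and so they are morphisms of $\ell$-adic sheaves on $S_K$. It
follows that $\sE(-1)$ is a direct summand of $\sH(\sB)^{\otimes2}\otimes\Ql$ on
$S_K$.

Let $Y$ be the fibre product of $2a$ copies of $\sB$ over $S_K$. It is smooth and
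projective, and the Leray spectral sequence of $Y\to S_K$ degenerates. Hence
$H^i(S_{\bar k},\sE^{\otimes a})(-a)$ is a $\Gamma_K$-subquotient of
$H^{i+2a}(Y_{\bar K},\Ql)$. Spread $Y$ out to a smooth projective family over a
smooth $k$-variety $T$ with function field $K$. Both representations factor through
the quotient $\pi_1(T)$ of $\Gamma_K$. Restriction to a closed point of $T$ completes
the proof.
\end{proof}

We shall apply this to Shimura varieties. Suppose $d\geq2$ and $1\leq p\leq N/2$.
Let $V$ be a hermitian space of rank $N$ over $F$, of signature $(p,N-p)$ at
$\tau_0$ and $(0,N)$ at the other places. Put
\[
\mathbf G=Z\times\Res_{F^+/\bQ}U(V),\qquad
Z=\{z\in\Res_{F/\bQ}\bG_m\mid z\bar z\in\bG_m\}.
\]
With $(z,g)$ acting on $F\oplus V$ as $(z,zg)$, this group carries a Shimura datum
of PEL-type \cite{RSZ}. The component of its cocharacter $\mu$ in $Z$ is given by
$\Phi$. The component in the unitary group is $\pm(1^p,0^{N-p})$ at $\tau_0$, and is
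trivial at the other places. At a neat level, the Shimura variety $S$ is smooth and
projective of dimension $D=p(N-p)$, and the abelian scheme attached to $V$ satisfies
the hypothesis of Theorem~\ref{kuga}. We regard $S$ as defined over a number field
$k\subset\bC$ containing the Galois closure of $F$.

Given integers $\alpha_1\geq\dots\geq\alpha_p\geq0$ with sum $a$, put
\begin{equation}
\label{lambda}
\lambda=(\alpha_1,\dots,\alpha_p,0,\dots,0,-\alpha_p,\dots,-\alpha_1)\in\bZ^N.
\end{equation}
The representation $\xi_\lambda$ of $GL_N$ with highest weight $\lambda$ is
self-dual, and is a summand of $\End(\bC^N)^{\otimes a}$. Hence the sheaf $\sV_\xi$
on $S$ attached to $\xi=\bigotimes_{\tau\in\Phi}\xi_\lambda$ is a summand of
$\sE^{\otimes a}$.

Let $\sigma$ be an automorphic representation of $U(V)$, extended trivially to $Z$,
with nonzero invariants at the chosen level. Assume that its component at each
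definite place is $\xi_\lambda$, and that at $\tau_0$ it is the holomorphic discrete
series with the infinitesimal character of $\xi_\lambda$. Assume that it agrees, at
almost all places split in $F$, with a conjugate self-dual representation $\Pi$ of
$GL_N(\bA_F)$. Let
\[
H\subset H^D(S_{\bar k},\sV_\xi)(-a)
\]
be the summand on which the unramified Hecke operators act as they do on $\sigma$.

\begin{proposition}
\label{shimura}
The representation $H$ has the following properties.
\begin{enumerate}
\item It is geometric.
\item $D+2a\in\HT_\tau(H)$ for some $\tau$.
\item Embed $F$ in $k$ by a suitable one of $\tau_0$, $\bar\tau_0$. At almost every
prime $\mathfrak q$ of $k$ of degree one, each Frobenius eigenvalue on $H$ is
$(N\mathfrak q)^{(D+2a)/2}$ times an eigenvalue of the $p$-th exterior power of the
Satake class of $\Pi$ at $\mathfrak q\cap F$.
\end{enumerate}
\end{proposition}

\begin{proof}
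Statement (1) follows from Theorem~\ref{kuga}.

The variation $\sV_\xi$ has weight zero, and by \eqref{lambda} its extreme Hodge
types are $(a,-a)$ and $(-a,a)$. The part of $H^D(S_{\bC},\sV_\xi)$ of type
$(D+a,-a)$ is $H^0(S_{\bC},\Omega^D\otimes F^a\sV_\xi)$, and this is where the
holomorphic discrete series contributes \cite{Zuc}. So the Hodge type $(D+2a,0)$
occurs in $H$. Up to a Tate twist, $H$ is cut out of the cohomology of a fibre power
of $\sA$ by a linear combination of algebraic correspondences, built from
endomorphisms, permutations, the polarization and Hecke operators. The Hodge--Tate
comparison theorem \cite{Fal} now gives (2), with $\tau$ the embedding
$k\subset\bC\cong\Ql$.

Let $q=N\mathfrak q$. Then $\mathbf G$ splits over $\bQ_q$. For almost all such $q$,
the congruence relation says that every Frobenius eigenvalue on $H(a)$ is an
eigenvalue of $q^{D/2}r(t_q)$. Here $t_q$ is the Satake class of $\sigma_q$, and $r$
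is the representation of the dual group with extreme weight $\pm\mu$, the sign
depending only on the normalizations. This is due to Wedhorn \cite{Wed}; see
\cite{DHKZ} for a general form with coefficients. Since $\sigma$ is trivial on $Z$,
the description of $\mu$ shows that $r(t_q)$ is the $p$-th exterior power of the
Satake class of $\Pi$ at $\tau_0^{-1}(\mathfrak q)$, or its inverse. Replacing
$\tau_0$ by $\bar\tau_0$ interchanges the two cases, because $\Pi$ is conjugate
self-dual. This proves (3).
\end{proof}

\section{Exterior Powers of Regular Motives}

\begin{theorem}
\label{exterior}
If $\rho$ is admissible of dimension $n$, and $1\leq p\leq n/2$, then $U_p(\rho)$ is
geometric.
\end{theorem}

\begin{proof}
Take $F$, $v$, $\pi$ and $\rho'$ as in Proposition~\ref{automorphy}. Choose a CM-type
$\Phi$ of $F$ and $\tau_0\in\Phi$. We have $b_p>0$. Write
\[
\{b_1,\dots,b_n\}\cup\{b_p,\,b_p-1,\,\dots,\,-b_p\}=\{a_1>\dots>a_N\},
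\]
and let $J$ be the set of those $a_i$ which are not among $b_1,\dots,b_n$. Then
$N=2p+2b_p-1$, the $a_i$ lie in $\frac{N-1}2+\bZ$, and
\begin{equation}
\label{extremes}
a_i=b_i\quad(i\leq p),\qquad a_{N+1-i}=-a_i\quad(1\leq i\leq N).
\end{equation}
For $p\leq i\leq N+1-p$ we have $a_i=\frac{N+1}2-i$. Hence the dominant weight
$\lambda=(a_i-\frac{N+1}2+i)_i$ has the form \eqref{lambda}, and $\xi_\lambda$ has
infinitesimal character $(a_1,\dots,a_N)$. With $a=\alpha_1+\dots+\alpha_p$ and
$D=p(N-p)$ we get
\begin{equation}
\label{degree}
D+2a=p(N-p)+\sum_{i=1}^p\bigl(2b_i-(N+1-2i)\bigr)=w_p.
\end{equation}

For each $j\in J$ choose a conjugate self-dual Hecke character $\chi_j$ of $F$ with
exponent $j$ at every $\tau\in\Phi$. We require that the local characters
$\chi_{j,v}$ be distinct, and that none of them be a constituent of the parameter of
$\pi_v$. Such a choice is possible. Indeed, the compact group
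$U_1(F^+_\infty)\times U_1(F^+_v)$ embeds in $U_1(F^+)\backslash U_1(\bA_{F^+})$, so
each of its characters extends to the latter group. Composing with
$x\mapsto x/\bar x$, we obtain Hecke characters with any prescribed integral
exponents, and with infinitely many possible components at $v$. For half-integral
exponents, multiply by a fixed unitary Hecke character whose restriction to the
ideles of $F^+$ is the quadratic character of $F/F^+$.

Let $\Pi$ be the isobaric sum of $\pi$ and the $\chi_j$. It has exponents
$a_1,\dots,a_N$ at every embedding. A conjugate self-dual cuspidal representation
shares its sign with its local parameters \cite[\S2.4]{Mok}, and the sign of
$(z/\bar z)^{a_i}$ is $(-1)^{2a_i}=(-1)^{N-1}$. As the exponents are distinct, all
the summands of $\Pi$ have sign $(-1)^{N-1}$. The groups $\sS$ and $\sS_u$ of
\S\ref{groups} are therefore defined.

We claim that $\sS\to\sS_v$ is injective. Let $s$ be a size for which the monodromy
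operator of $\pi_v$ has an odd number of Jordan blocks. These blocks come from the
constituents of the form $\varphi\boxtimes S_s$, where $\varphi$ is an irreducible
representation of the Weil group and $S_s$ is the irreducible representation of
$SL_2$ of dimension $s$. The constituents which are not conjugate self-dual come in
pairs of equal dimension and multiplicity. Those of sign $(-1)^N$ have even
multiplicity. So some constituent of sign $(-1)^{N-1}$ has odd multiplicity, and the
image of $\pi$ in $\sS_v$ is nonzero. The $\chi_j$ map to distinct basis vectors
which do not appear in the image of $\pi$. This proves the claim.

At the archimedean places choose the characters $\eta_u$ corresponding to the
hermitian spaces and representations prescribed in \S\ref{typeIV}. These
representations lie in the packets of $\Pi$, since they are discrete series with
infinitesimal character $(a_1,\dots,a_N)$. At the finite places other than $v$ take
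$\eta_u=1$. By the claim, we can choose $\eta_v$ so that $\prod_u\eta_u$ is trivial
on $\sS$. Theorem~\ref{multiplicity} gives a hermitian space $V$ and an automorphic
representation $\sigma$ as in \S\ref{typeIV}. Let $H$ be the resulting representation
of $\Gamma_k$, and embed $F$ in $k$ as in Proposition~\ref{shimura}(3).

Let $\psi_j$ be the Galois character attached to the algebraic Hecke character
$\chi_j|\cdot|^{-w/2}$, and put
\[
R=\Bigl(\bigwedge\nolimits^p\bigl(\rho'\oplus\textstyle\bigoplus_{j\in J}\psi_j\bigr)\Bigr)
(h_1+\dots+h_p).
\]
This representation is pure of weight $w_p$. By \eqref{degree} and
Proposition~\ref{shimura}(3), every Frobenius eigenvalue on $H$ is one on $R$, at
almost all primes of $k$ of degree one.

At every $\tau$, the weights of $\rho'\oplus\bigoplus_j\psi_j$ are the distinct
integers $\frac w2-a_i$. By \eqref{extremes}, the $p$ largest of them belong to
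$\rho'$. So the largest $\tau$-weight of $R$ has multiplicity one and occurs in the
twist of $\bigwedge^p\rho'$. On an open subgroup we have $\rho'=\rho$, and by
\eqref{range} this weight equals $w_p$ and occurs in $U_p(\rho)$. By \eqref{degree}
and Proposition~\ref{shimura}(2), it is also a $\tau$-weight of $H$ for some $\tau$.
Lemma~\ref{recognition} shows that, after a finite extension, $U_p(\rho)$ is a
constituent of $H$, which is geometric.
\end{proof}

Proposition~\ref{reduction} and Theorem~\ref{exterior} together give our main result.

\begin{theorem}
\label{main}
Let $\rho_1,\dots,\rho_r$ be admissible representations, and let $k$ be a number
field containing their base fields. Let $U$ be a $\Gamma_k$-subquotient of a tensor
product of characters and of copies of the $\rho_i$ and their duals. Then every
effective Tate twist of $U$ is geometric.
\end{theorem}

\begin{remark}
The varieties produced by the proof are, over $\overline{\bQ}$, unions of products of
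CM abelian varieties and of abelian schemes over compact unitary Shimura varieties.
The characters $\chi_j$ serve to keep the fundamental weights of index $i$, with
$p<i<N-p$, out of the coefficient system. The hypothesis on the signature in
\cite{Ab12} plays a similar role, since under it there are no such indices.

Even orthogonal groups are not covered. Their standard weights do not form a chain,
and one half of the middle exterior power is missed. The corresponding phenomenon for
abelian varieties of type III is studied in \cite{Ab02}.
\end{remark}

\section{The General Hodge Conjecture}

We take the Tate conjecture to include the semisimplicity of the Galois action.

\begin{theorem}
\label{ghc}
Let $X$ be a product of smooth projective varieties over a number field
$k\subset\bC$. Suppose that, after a finite extension, every irreducible constituent
of the cohomology of every factor is a character or the restriction of an admissible
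representation. Let $V\subset H^i(X_{\bar k},\Ql)$ be a subspace which is stable
under an open subgroup of $\Gamma_k$, and whose Hodge--Tate weights are all at
least~$c$.
\begin{enumerate}
\item Every constituent of $V(c)$ occurs in $H^{i-2c}$ of a smooth projective
variety.
\item The Tate conjecture over number fields implies that $V$ is supported on a
closed subset of codimension at least $c$.
\item The Tate conjecture over number fields and the usual Hodge conjecture for
$X_{\bC}\times X_{\bC}$ imply the general Hodge conjecture for $X_{\bC}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By the K\"unneth formula and Theorem~\ref{main}, $V(c)$ is geometric. It is pure of
weight $i-2c$, which gives (1).

For (2), semisimplicity and (1) give a smooth projective $Y$ and an equivariant map
$H^{i-2c}(Y_{\bar k},\Ql)\to H^i(X_{\bar k},\Ql)(c)$ with image $V(c)$. Multiplying
the components of $Y$ by projective spaces, we may assume that it has pure dimension
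$e$. The map is then a Tate class of codimension $e+c$ on $Y\times X$. So it is
induced by a linear combination of subvarieties of dimension $\dim X-c$, and $V$ is
supported on the union of their images in $X$.

For (3), let $W\subset H^i(X_{\bC},\bQ)$ be a Hodge substructure with $W(c)$
effective. A projector onto $W$ which respects the Hodge structure is algebraic by
hypothesis. It is therefore given by a cycle with rational coefficients defined over
a finite extension $k'$ of $k$. Then $W\otimes\Ql$ is stable under $\Gamma_{k'}$. At
every embedding, its Hodge--Tate weights are the jumps of the Hodge filtration on the
image of the projector in $H^i_{\mathrm{dR}}(X/k')$. These are at least $c$. By (2),
$W$ is supported in codimension $c$.
\end{proof}

\begin{corollary}
Let $X_1,\dots,X_r$ be Calabi--Yau threefolds over totally real fields, with
$h^{1,0}=h^{2,0}=0$ and $h^{2,1}=1$. Suppose that, for each $j$, the Galois image on
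$H^3(X_j)$ is Zariski dense in $GSp_4$, and the monodromy operator at some finite
place not above $\ell$ has rank $1$ or $3$. Let $A$ be an abelian variety of CM-type.
Then the conclusions of Theorem~\ref{ghc} hold for
$X_1^{m_1}\times\dots\times X_r^{m_r}\times A$, for all $m_1,\dots,m_r\geq0$.
\end{corollary}

\begin{proof}
By Remark~\ref{motives}, $H^3(X_j)$ is admissible. The rest of the cohomology of
$X_j$ is spanned by algebraic classes. Over a large enough number field it is
therefore a sum of characters, and so is the cohomology of $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab97} S. Abdulali, \emph{Abelian varieties and the general Hodge
conjecture}, Compositio Math. \textbf{109} (1997), 341--355.

\bibitem{Ab02} S. Abdulali, \emph{Hodge structures on abelian varieties of type III},
Ann. of Math. \textbf{155} (2002), 915--928.

\bibitem{Ab05} S. Abdulali, \emph{Hodge structures of CM-type}, J. Ramanujan Math.
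Soc. \textbf{20} (2005), 155--162.

\bibitem{Ab12} S. Abdulali, \emph{Tate twists of Hodge structures arising from
abelian varieties of type IV}, J. Pure Appl. Algebra \textbf{216} (2012), 1164--1170.

\bibitem{AC} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the
advanced theory of the trace formula}, Ann. of Math. Studies 120, 1989.

\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'{\i}nguez and
S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of
classical groups}, arXiv:2410.13504.

\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential
automorphy and change of weight}, Ann. of Math. \textbf{179} (2014), 501--609.

\bibitem{BR} D. Blasius and J. Rogawski, \emph{Motives for Hilbert modular forms},
Invent. Math. \textbf{114} (1993), 55--87.

\bibitem{Car} A. Caraiani, \emph{Local-global compatibility and the action of
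monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012), 2311--2413.

\bibitem{CZ} R. Chen and J. Zou, \emph{Arthur's multiplicity formula for even
orthogonal and unitary groups}, arXiv:2103.07956.

\bibitem{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic
lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108}
(2008), 1--181.

\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and
the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem{De71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES
\textbf{40} (1971), 5--57.

\bibitem{De82} P. Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in
Math. 900, Springer, 1982, 9--100.

\bibitem{Fal} G. Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc.
\textbf{1} (1988), 255--299.

\bibitem{vG} B. van Geemen, \emph{Half twists of Hodge structures of CM-type},
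J. Math. Soc. Japan \textbf{53} (2001), 813--833.

\bibitem{Gro} A. Grothendieck, \emph{Hodge's general conjecture is false for trivial
reasons}, Topology \textbf{8} (1969), 299--303.

\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split
groups}, arXiv:2611.26750.

\bibitem{HSBT} M. Harris, N. Shepherd-Barron and R. Taylor, \emph{A family of
Calabi--Yau varieties and potential automorphy}, Ann. of Math. \textbf{171} (2010),
779--813.

\bibitem{KMSW} T. Kaletha, A. M\'{\i}nguez, S. W. Shin and P.-J. White,
\emph{Endoscopic classification of representations: inner forms of unitary groups},
arXiv:1409.3731.

\bibitem{KM} N. Katz and W. Messing, \emph{Some consequences of the Riemann
hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974),
73--77.

\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of
quasi-split unitary groups}, Mem. Amer. Math. Soc. \textbf{235} (2015), no.~1108.

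\bibitem{Mum} D. Mumford, \emph{A note of Shimura's paper ``Discontinuous groups and
abelian varieties''}, Math. Ann. \textbf{181} (1969), 345--351.

\bibitem{Nek} J. Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of
\'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{51} (2018), 1179--1252.

\bibitem{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties},
preprint, 2026, github.com/openai/math.

\bibitem{PT} S. Patrikis and R. Taylor, \emph{Automorphy and irreducibility of some
$l$-adic representations}, Compositio Math. \textbf{151} (2015), 207--229.

\bibitem{RSZ} M. Rapoport, B. Smithling and W. Zhang, \emph{On Shimura varieties for
unitary groups}, Pure Appl. Math. Q. \textbf{17} (2021), 773--837.

\bibitem{Shin} S. W. Shin, \emph{Galois representations arising from some compact
Shimura varieties}, Ann. of Math. \textbf{173} (2011), 1645--1741.

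\bibitem{Voi} C. Voisin, \emph{Remarks on zero-cycles of self-products of varieties},
Moduli of vector bundles, Lecture Notes in Pure and Appl. Math. 179, Dekker, 1996,
265--285.

\bibitem{Wed} T. Wedhorn, \emph{Congruence relations on some Shimura varieties},
J. Reine Angew. Math. \textbf{524} (2000), 43--71.

\bibitem{Zuc} S. Zucker, \emph{Locally homogeneous variations of Hodge structure},
Enseign. Math. \textbf{27} (1981), 243--276.

\end{thebibliography}

\end{document}
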